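\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Critical zeros of twisted $\mathrm{GL}(4)$ $L$-functions]{Critical Zeros of Twisted $\mathrm{GL}(4)$ $L$-functions and Mean Values along a Prescribed Euler Product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be any unitary cuspidal automorphic representation of $\mathrm{GL}_4(\mathbb A_{\mathbb Q})$. We show that, on average over primitive characters $\chi$ of conductor at most $Q$, a proportion $\gg(\log\log Q)^{-1/2}$ of the zeros of $L(s,\Pi\times\chi)$ in any fixed range of heights lie on the critical line. For the derivative of the completed $L$-function we obtain a positive proportion. Both results are unconditional.

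In degree four the approximate functional equation is as long as the family is large, which leaves no room for a mollifier of positive length. In its place we prove mean value theorems in which the partial Euler products are prescribed at every scale, and combine them with a ballot theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zeros on the critical line}

Hardy and Littlewood \cite{HL21} located zeros of $\zeta(s)$ on the critical line by comparing short integrals of Hardy's function and of its absolute value. Selberg \cite{Sel42} added a mollifier and reached a positive proportion, and Levinson \cite{Lev74} found a second method that gives much better constants. Hafner \cite{Haf83} carried Selberg's theorem to degree two.

In higher degree, such proportions are known after averaging over a family. Conrey, Iwaniec and Soundararajan \cite{CIS11,CIS13} developed the Asymptotic Large Sieve for the family of all primitive Dirichlet twists. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT26} recently used it to obtain the proportion $1/9$ for twists of a cusp form on $\mathrm{PGL}_3$, assuming self-duality or a fourth moment bound for the coefficients.

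These arguments stop before degree four. The family has about $Q^2$ members, while an $L$-function of degree $r$ is a sum of length $Q^{r/2}$. The large sieve therefore admits a mollifier of length $Q^{2-r/2}$, which is $1$ when $r=4$. The pair correlation method of Alp\"oge and Furman \cite{AF26} (see also \cite{Lam26}) meets the same limit, since the matrix to which it would be applied has only half as many rows as there are zeros. Even the existence of one twist with non-zero central value was established only recently, by Radziwi\l\l\ and Yang \cite{RY23}.

Fix a unitary cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_4(\mathbb A_{\mathbb Q})$ of conductor $\fq$, and a bounded interval $\mathcal I$ of positive length. Let $N(\mathcal I;\chi)$ count the non-trivial zeros of $L(s,\Pi\times\chi)$ with ordinate in $\mathcal I$, with multiplicity. Let $N_0(\mathcal I;\chi)$ count the distinct zeros of odd order among them on $\re s=1/2$.

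\begin{cor}\label{cor:main}
For all large $Q$,
\[
\sum_{\substack{q\le Q\\ (q,\fq)=1}}\ \sumstar_{\chi\,(q)}N_0(\mathcal I;\chi)\ \gg\ \frac{Q^2\log Q}{\sqrt{\log\log Q}}\ \gg\ \frac1{\sqrt{\log\log Q}}\sum_{\substack{q\le Q\\ (q,\fq)=1}}\ \sumstar_{\chi\,(q)}N(\mathcal I;\chi).
\]
\end{cor}

The second inequality is the standard bound $N(\mathcal I;\chi)\ll\log 2q$. Neither self-duality nor any unproved estimate for the coefficients is assumed. The result applies, for example, to cuspidal symmetric cubes and Rankin--Selberg products of Maass forms.

Corollary \ref{cor:main} falls short of a positive proportion by the factor $\sqrt{\log\log Q}$; see Section \ref{sec:limit}. This factor disappears after one differentiation. Write $\Lambda$ for the completed $L$-function.

\begin{cor}\label{cor:deriv}
For all large $Q$, the functions $\Lambda'(s,\Pi\times\chi)$ in the same family have in total $\gg Q^2\log Q$ distinct zeros on the segment $1/2+i\mathcal I$.
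\end{cor}

This is a positive proportion of their zeros with ordinate in $\mathcal I$. Indeed, those zeros lie in the critical strip by the Hadamard factorization, and there are $O(\log 2q)$ of them for each $\chi$ by Jensen's formula. The corresponding problem for $\zeta(s)$ was studied by Conrey \cite{Con83}.

\subsection{Two mean value theorems}\label{sec:mvt}

Let $\lambda(n)$ and $\mu_\Pi(n)$ be the Dirichlet coefficients of $L(s,\Pi)$ and $1/L(s,\Pi)$. Put $\cL=\log Q$ and $J=\log\cL$. Fix a smooth non-zero $W\ge0$ supported on $[1,2]$. Let $w\ge0$ be a Schwartz function whose Fourier transform has compact support, and write $\|w\|=\int w$. Our family average is
\[
\bE[F]:=\frac1{Q^2}\sum_{(q,\fq)=1}W\Big(\frac qQ\Big)\sumstar_{\chi\,(q)}\int_{\mathbb R}F(\chi,t)\,w(t)\,dt.
\]
We compare it with the expectation $\E$ in the \emph{random model}. There $\chi(n)n^{-it}$ is replaced by a completely multiplicative $X(n)$, whose values $X(p)$ are independent and uniform on the unit circle.

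The first theorem is a large sieve inequality that admits twists by both $\chi$ and $\overline\chi$ and loses no logarithm.

\begin{thm}\label{thm:sieve}
Let $\exp(J^2)\le K\le Q^{1/30}$ and $z\ge1$. Let $V$ be smooth and supported on $(0,Q^2K^{-30}]$, with $x^iV^{(i)}(x)\ll_i1$. Put
\[
B=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+it}}V(n),\qquad F=\sum_{a,b\le K}f(a,b)\chi(a)\overline\chi(b)\Big(\frac ab\Big)^{-it},
\]
where $|f(a,b)|\le K$ and $b$ runs over integers with no prime factor $\le z$. Let $F_q$ be $F$ without the terms for which $(ab,q)$ has a prime factor $>z$. Then
\[
\bE\big[|BF|^2\big]\ll\|w\|\max_{Q\le q\le2Q}\E|BF_q|^2+O_w(K^{-1}).
\]
\end{thm}

Two-sided twists allow us to prescribe the Euler product. Put $y_0=Q$ and $J_1=\lfloor J-100\log J\rfloor$. For $1\le k\le J_1$ let $y_k$ be the largest integer such that $\sum_{y_k<p\le Q}|\lambda(p)|^2/p\ge k$, and put $z=y_{J_1}$. By \eqref{mertens} below, $\log y_k\asymp e^{-k}\cL$ and $\log z\asymp J^{100}$. Define real numbers $x_k(t),x_k^*(t)$ and a short mollifier $M(t)$ by
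\[
x_k(t)+ix_k^*(t)=\sum_{y_k<p\le y_{k-1}}\frac{\lambda(p)\chi(p)}{p^{1/2+it}},\qquad
M(t)=\sum_{\substack{n\le z^J\\ p\mid n\Rightarrow p\le z}}\frac{\mu_\Pi(n)\chi(n)}{n^{1/2+it}}.
\]

Let $\psi$ be the partition of unity fixed in Section \ref{sec:not}. A \emph{$j$-path} is a sequence $\bu=(u_k)_{j<k\le J_1}$ with $u_k\in k^{-10}\mathbb Z$ and $|u_k|\le k$. We attach to it
\[
\Psi_\bu=\prod_k\psi\big(k^{10}(x_k(t)-u_k)\big),\qquad S(\bu)=\sum_ku_k,\qquad \fp(\bu)=\prod_k\fp_k(u_k),
\]
where $\fp_k(u)=k^{-10}\pi^{-1/2}e^{-u^2}$. The weight $\Psi_\bu$ selects the pairs $(\chi,t)$ for which $x_k\approx u_k$ for every $k$, and $\fp(\bu)$ is the Gaussian probability of that event.

Put $D_j=j^{40}e^{-j}\cL$. A \emph{window sum of scale $j$} is a sum
\begin{equation}\label{window}
B(t)=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+it}}\,v\Big(\frac{\log(Q^2/n)}{D_j}\Big),
\end{equation}
where the profile $v$ is a bump function on $[1,\infty)$ that is admissible in the sense of Section \ref{sec:not}.

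Finally, let $Z(t)=e^{i\theta(t)}L(1/2+it,\Pi\times\chi)$ be Hardy's function, and let $m$ be a large even integer. Let $B^\sharp$ be the sum \eqref{window} with $j=m$ and with $v$ replaced by the step function $\omega$ of Section \ref{sec:not}. Then $Z^\sharp:=2\re(e^{i\theta}B^\sharp)$ is the approximate functional equation for $Z$ with its last terms removed.

\begin{thm}\label{thm:path}
Let $m$ be large and even, and let $Q$ be large in terms of $m$ and $w$. Let $m\le j\le J_1$ and $|h|\le3/D_m$. For every $j$-path $\bu$ and every window sum $B$ of scale $j$,
\begin{align}
\bE[\Psi_\bu]&\ll\|w\|\,\fp(\bu),\label{mv0}\\
\bE\big[\Psi_\bu\,|M(t)B(t+h)|^2\big]&\ll\|w\|\,j^{40}e^{2S(\bu)}\fp(\bu).\label{mv2}
\end{align}
For every $m$-path $\bu$,
\begin{equation}\label{mv1}
\bE\big[\Psi_\bu\,|M(t)Z^\sharp(t+h)|\big]\gg\|w\|\,e^{m/8}e^{S(\bu)}\fp(\bu).
\end{equation}
The implied constants are independent of $m,j,h,\bu$ and $w$. The bound \eqref{mv0} holds for every integrable $w\ge0$.
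\end{thm}

\subsection{A ballot problem in place of a mollifier: sketch of the argument}

Suppose that $Z$ keeps its sign on an interval of length $2/D_m$ about $t$. Then the averages of $Z$ and $|Z|$ over that interval have the same size. By \eqref{mv1}, the average of $|Z^\sharp|$ is at least about $e^{m/8}$ times the Euler product up to $y_m$. The average of $Z^\sharp$ sees only the last few windows of $B^\sharp$, and by \eqref{mv2} it is at most about $m^{20}$ times the same product. So $Z$ changes sign, provided that $Z-Z^\sharp$ is small.

The difference $Z-Z^\sharp$ consists of one window sum for each scale $j>m$. By \eqref{mv2}, the sum of scale $j$ is governed by the Euler product up to $y_j$. We therefore need the product up to $y_m$ to dominate all the shorter ones. In other words, the random walk $x_{m+1}+\dots+x_j$ should stay above a slowly rising barrier for about $\log\log Q$ steps. That happens with probability of order $(\log\log Q)^{-1/2}$.

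Differentiation multiplies the sum of scale $j$ by $D_j$. For $\Lambda'$ a linearly falling barrier is then enough, and the walk stays above it with positive probability.

Several ingredients are adapted from earlier work. The divisor switching in Theorem \ref{thm:sieve} goes back to Hooley \cite{Hoo75} and to \cite{CIS11}. Its use just below length $Q^2$ in degree four comes from the work on the eighth moment by Chandee and Li \cite{CL14} and by Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR23}. Conditioning on small primes, Parseval's identity and ballot estimates were combined by Harper \cite{Har20}, who also introduced partitions of unity to transfer such conditioning to characters \cite{Har23}. Polynomial majorants for paths, with degrees depending on the scale, appear in the work of Arguin, Bourgade and Radziwi\l\l\ \cite{ABR20}. The gain in \eqref{mv1} has the same source as the lower bound for the first moment of $|\zeta|$; compare \cite{HS22}.

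\subsection{What is not proved}\label{sec:limit}

We do not know how to remove the factor $\sqrt{\log\log Q}$. Here is a heuristic reason to regard it as the limit of the present information. Our proof uses no correlation between the root number and the values $\chi(p)$. If they were independent, the window sums should attain their predicted sizes. Then $Z$ would be dominated by a slowly varying term, except when the walk stays positive. We expect that a positive proportion requires twisted mean values beyond the range of the large sieve. No optimality statement is claimed.

\subsection{Outline}

Sections \ref{sec:not} and \ref{sec:prelim} contain notation and standard estimates. Theorem \ref{thm:sieve} is proved in Section \ref{sec:off}. The random model is computed in Section \ref{sec:diag}, and Theorem \ref{thm:path} follows in Section \ref{sec:path}. The corollaries are deduced in Section \ref{sec:zeros}.

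\section{Notation and conventions}\label{sec:not}

Implied constants may depend on $\Pi$, $\mathcal I$ and the fixed test functions. The letter $C$ denotes such a constant. An asterisk restricts a sum to primitive characters or to reduced residues. We normalize Fourier transforms by $v(x)=\int\widehat v(\tau)e^{i\tau x}d\tau$.

\begin{itemize}
\item We fix $\psi\ge0$ with $\int\psi=1$, with $\widehat\psi$ smooth and supported on $[-1,1]$, and with $\psi(x)\ll e^{-\sqrt{|x|}}$. The squared modulus of the Fourier transform of a Gevrey bump function will do. Then $\sum_{n\in\mathbb Z}\psi(x-n)=1$, and $|\psi^{(i)}|\le1$ for all $i$.
\item We fix a non-decreasing $\omega$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, with $|\omega^{(i)}|\le C^{i+1}(i!)^{3/2}$.
\item A profile $v$ is \emph{admissible} if it is supported on a subinterval of $[1,\infty)$ of length $10$ and $|v^{(i)}|\le A^{i+1}(i!)^{3/2}$, where $A$ is a fixed constant, large in terms of $\omega$. Then $\widehat v(\tau)\ll e^{-\sqrt{|\tau|}}$.
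\item We abbreviate $L(s,\chi)=\sum\lambda(n)\chi(n)n^{-s}$ and $\sigma_p=\sum_{i\ge1}|\lambda(p^i)|^2p^{-i}$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The coefficients}

Let $\vartheta=1/2-1/17$. By \cite{LRS99,MS04}, the Satake parameters of $\Pi$ and of its twists have modulus at most $p^\vartheta$, and their gamma factors are holomorphic for $\re s>\vartheta$. Rankin--Selberg theory, including its prime number theorem (see \cite{LWY05}), gives
\begin{equation}\label{RS}
\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad\sum_{p\le x}|\lambda(p)|^2\log p\ll x.
\end{equation}

Let $b(p^i)$ be the $i$-th power sum of the Satake parameters. Kim \cite{Kim06} proved for $\mathrm{GL}_4$ that $\sum_p|b(p^i)|^2(\log p)^2p^{-i}<\infty$ for each $i\ge2$. It follows that
\begin{equation}\label{H}
\sum_p\sum_{i\ge2}\frac{|\lambda(p^i)|^2\log p^i}{p^i}<\infty.
\end{equation}
For $i\ge9$ the pointwise bound suffices. For smaller $i$ use $i\lambda(p^i)=\sum_{l=1}^ib(p^l)\lambda(p^{i-l})$, bounding $\lambda(p^{i-l})$ pointwise when $l<i$. Evaluating $\log L(s,\Pi\times\widetilde\Pi)$ at $s=1+1/\log x$, and using \eqref{RS} and the simple pole at $s=1$, we also obtain
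\begin{equation}\label{mertens}
\sum_{p\le x}\frac{|\lambda(p)|^2}p=\log\log x+O(1),\qquad\sum_{p\le x}\sigma_p=\log\log x+O(1).
\end{equation}

Call $n$ \emph{$y$-rough} if it has no prime factor $\le y$.

\begin{lem}\label{lem:rough}
For $y\ge2$ and $x>0$, the sum of $|\lambda(n)|^2/n$ over $y$-rough $n\in[x,xy]$ is $O(1)$.
\end{lem}

\begin{proof}
By \eqref{mertens}, the sum over all $y$-rough $n\le xy$ is $O(1)$ if $x\le y$, and is $O(\log x/\log y)$ otherwise. Suppose $x>y$, and insert $\log x\le\sum_{p^i\|n}\log p^i$. For fixed $n/p^i$, the sum of $|\lambda(p^i)|^2p^{-i}\log p^i$ is $O(\log y)$ by \eqref{RS} and \eqref{H}. Summing over $n/p^i$ gives $O(\log x)$, as required.
\end{proof}

\subsection{The approximate functional equation}

Let $\chi$ be primitive modulo $q\asymp Q$, with $(q,\fq)=1$. The completed $L$-function is $(\fq q^4)^{s/2}\gamma(s)L(s,\chi)$, where $\gamma$ depends only on the parity of $\chi$. The functional equation reads
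\[
L(s,\chi)=\mathfrak X(s)\overline{L(1-\bar s,\chi)},\qquad \mathfrak X(s)=\epsilon_\chi(\fq q^4)^{1/2-s}\,\overline{\gamma(1-\bar s)}/\gamma(s).
\]
We choose a smooth real $\theta$ with $\mathfrak X(1/2+it)=e^{-2i\theta(t)}$. Stirling's formula gives
\begin{equation}\label{theta}
\theta'(t)-2\cL\ll1+|t|,\qquad\theta''(t)\ll1,\qquad\frac d{dt}\log|\gamma(\tfrac12+it)|\ll1.
\end{equation}
By \cite[Theorem 5.3]{IK04},
\begin{equation}\label{AFE}
Z(t)=2\re\Big(e^{i\theta(t)}\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+it}}V_t(n)\Big),\quad
V_t(n)=\int_{(2)}\Big(\frac{\sqrt\fq\,q^2}n\Big)^s\frac{\gamma(\frac12+it+s)}{\gamma(\frac12+it)}\frac{e^{s^2}ds}{2\pi is}.
\end{equation}

\begin{lem}\label{lem:hybrid}
For $R,T\ge1$,
\[
\sum_{f\le R}\ \sumstar_{\chi\,(f)}\int_{-T}^T|L(\tfrac12+i\tau,\chi)|^2d\tau\ll(RT)^2(\log2RT)^C.
\]
\end{lem}

\begin{proof}
On $\re s\ge1/2$ the series $L(s,\chi)$ differs from $L(s,\Pi\times\chi)$ by bounded Euler factors at primes dividing $\fq$. The conductor of $\Pi\times\chi$ is at most $\fq f^4$ by \cite{BH97}. Split its approximate functional equation into ranges $n\asymp N$. Move the contour to $\re s=1/\log2RT$ if $N\le(RT)^2$, and leave it on $\re s=2$ otherwise. By Gallagher's hybrid large sieve \cite{Gal70} and \eqref{RS}, each range has mean square
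\[
\ll(R^2T+N)\min\big(1,(RT)^8N^{-4}\big)(\log2RT)^2.
\]
Now apply Minkowski's inequality.
\end{proof}

Let $Z_\infty$ be the expression \eqref{AFE} with $V_t(n)$ replaced by $V_t(n)-\omega(\log(Q^2/n)/D_{J_1})$.

\begin{lem}\label{lem:deep}
For $|h|\le1$ we have $\bE\big[|Z_\infty(t+h)|^2+|Z_\infty'(t+h)|^2\big]\ll_wJ^C$.
\end{lem}

\begin{proof}
Fix $t$, split into ranges $n\asymp N$, and use the large sieve in $\chi$. If $N>Q^2$, the contour $\re s=2$ gives mean square $\ll(1+|t|)^C(Q^2/N)^3$.

If $N\le Q^2$, write the weight as $(V_t-1)+(1-\omega)$. The first part is an integral over $\re s=-1/20$, and gives mean square $\ll(1+|t|)^C(N/Q^2)^{1/10}$. The second part gives $O(1)$, and occurs in only $O(D_{J_1})=O(J^{140})$ ranges.

Differentiating in $t$ inserts the factor $i(\theta'-\log n)$ or differentiates the gamma quotient. By \eqref{theta}, the same argument applies.
\end{proof}

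\subsection{Short polynomials}

Call $F=\sum f(a,b)\chi(a)\overline\chi(b)(a/b)^{-it}$ a polynomial \emph{of size at most $K$} if $a,b\le K$ and $\sum|f(a,b)|\le K$. For $(ab,q)=1$ we have $\sum^*_\chi\chi(a)\overline\chi(b)=\sum_{d\mid(q,a-b)}\phi(d)\mu(q/d)$. This is the number $\phi^*(q)$ of primitive characters when $a=b$, and has modulus at most $|a-b|$ otherwise. Hence, for $F$ of size at most $Q^{1/10}$ and any integrable $w\ge0$,
\begin{equation}\label{orth}
\bE[F]=\frac{\|w\|}{Q^2}\sum_{(q,\fq)=1}W\Big(\frac qQ\Big)\phi^*(q)\,\E^{(q)}F+O(\|w\|Q^{-4/5}),
\end{equation}
where $\E^{(q)}$ is the random model with $X(p)=0$ for $p\mid q$. In particular $\bE[1]\asymp\|w\|$.

\subsection{Ballot estimates}

Let $\mathcal S_i$ be a random walk whose steps are independent centred Gaussians of variance $1/2$. For $n\ge1$ and $H\ge0$,
\begin{equation}\label{ballot}
\mathbb P\big(\mathcal S_i\ge i^{1/4}\text{ for }1\le i\le n\big)\gg\frac1{\sqrt n},\qquad
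\mathbb P\big(\mathcal S_i\ge-H\text{ for }1\le i\le n\big)\ll\frac{1+H}{\sqrt n}.
\end{equation}
See \cite[Section 3]{PP95}. The lower bound is proved there for every increasing barrier $f(i)$ with $\sum f(i)i^{-3/2}<\infty$, imposed from some fixed step onward. The finitely many earlier steps may be included by Harris's correlation inequality.

\section{The off-diagonal: divisor switching and the proof of Theorem \ref{thm:sieve}}\label{sec:off}

Since we want only an upper bound, we may pass to additive characters. This avoids all coprimality conditions on the long variables.

\begin{lem}\label{lem:add}
Let $V_1$ be supported on $x\asymp N$, with $x^iV_1^{(i)}(x)\ll_iP^i$ for some $P\ge1$. Put $A(\alpha)=\sum\lambda(n)n^{-1/2}V_1(n)e(n\alpha)$. For $R,T\ge1$ and an integer $g\ge1$,
\[
\sum_{d\le R}\ \sum_{b\,(d)}\ \frac NT\int_{|\beta|\le T/N}\Big|A\Big(\frac{gb}d+\beta\Big)\Big|^2d\beta\ll P^CgR^2T(\log2RT)^C.
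\]
The same bound holds with $T=1$ if the average over $\beta$ is replaced by the value at $\beta=0$.
\end{lem}

\begin{proof}
A reduced fraction of denominator $d'$ occurs at most $gR/d'$ times among the $gb/d$ modulo $1$. After a dyadic decomposition in $d'$, it suffices to treat $g=1$ and reduced residues $b$.

Apply Parseval's identity on $(\mathbb Z/d)^\times$. Let a character modulo $d=fr$ be induced by the primitive character $\chi$ modulo $f$. By \cite[Lemma 3.2]{IK04},
\[
\sumstar_{b\,(d)}\overline\chi(b)e(bn/d)=\tau(\overline\chi)\sum_{l\mid(n,r)}l\,\mu(r/l)\overline\chi(r/l)\chi(n/l).
\]
Let $\mathcal D(s)$ be the Dirichlet series whose coefficients are $\lambda(n)$ times this sum. On $\re s\ge1/2$ we have $\sum_n\lambda(ln)\chi(n)n^{-s}\ll l^{\vartheta+\epsilon}|L(s,\chi)|$, and so
\[
\mathcal D(s)\ll\sqrt d\,r^{\vartheta+\epsilon}|L(s,\chi)|.
\]

The corresponding component of $A(b/d+\beta)$ is
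\[
\frac1{2\pi}\int_{\mathbb R}\mathcal D(\tfrac12+i\tau)\int_0^\infty V_1(x)e(x\beta)x^{i\tau}\frac{dx}x\,d\tau.
\]
For the range $|\tau|\le CT$, apply Plancherel's theorem first in $\beta$ and then in $\log x$. For larger $|\tau|$ the inner integral is $O(P^C|\tau|^{-20})$ by parts. The mean square over $\beta$ is therefore
\[
\ll\frac{P^C}T\int_{\mathbb R}|\mathcal D(\tfrac12+i\tau)|^2\Big(1+\frac{|\tau|}T\Big)^{-10}d\tau.
\]
At $\beta=0$ the same bound, with $T=1$, follows from Cauchy's inequality. Divide by $\phi(d)$, and sum over $\chi$ and $f\le R/r$ using Lemma \ref{lem:hybrid}. The remaining series $\sum_rr^{2\vartheta+2\epsilon-2}$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
For $\chi$ modulo $q$ we have $F=F_q$, and every $b$ occurring in $F_q$ is coprime to $q$. Write $\chi(an\bar b)$ as a Gauss sum and use Bessel's inequality, as in the usual proof of the multiplicative large sieve. With $\nu(n)=\lambda(n)n^{-1/2}V(n)$, this gives
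\[
\sumstar_{\chi\,(q)}|BF|^2\le\sumstar_{\alpha\,(q)}\Big|\sideset{}{'}\sum_{a,b}f(a,b)\sum_n\nu(n)\Big(\frac{an}b\Big)^{-it}e\Big(\frac{\alpha an\bar b}q\Big)\Big|^2,
\]
where the dash restricts to the terms of $F_q$. Drop the condition $(q,\fq)=1$ and open the square.

For each quadruple $(a,b,a',b')$ put $g=ab'$ and $g'=a'b$, and let $r$ be the product of the primes $>z$ dividing $gg'$. Thus $g,g'\le K^2$ and $r\le K^4$. The coefficient of $f(a,b)\overline{f(a',b')}$ is
\begin{equation}\label{tuple}
\sum_{n,n'}\nu(n)\overline{\nu(n')}\int\Big(\frac{gn}{g'n'}\Big)^{-it}w(t)\,dt\sum_{\substack{(cd,r)=1\\ d\mid gn-g'n'}}\mu(c)\,d\,W\Big(\frac{cd}Q\Big).
\end{equation}
Here we have expanded the Ramanujan sum, writing $q=cd$. Summed over all quadruples, the terms $gn=g'n'$ give exactly $\|w\|\sum_qW(q/Q)\phi(q)\E|BF_q|^2$. It remains to show that the other terms of \eqref{tuple} contribute $O_w(Q^2K^{-7})$.

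Localize smoothly to $n\asymp N_1$ and $n'\asymp N_2$. As $\widehat w$ has compact support, we may assume that
\[
gN_1\asymp_wg'N_2=:Y\ll Q^2K^{-28}.
\]
Fix $t$, and absorb $n^{-it}$ and $n'^{-it}$ into the weights. Call the resulting exponential sums $A_1$ and $A_2$. Lemma \ref{lem:add} applies to them with $P=1+|t|$. We suppress the powers of $P$, which are absorbed by $w$.

\emph{The terms with $c>K^{10}$.} Restoring the diagonal costs $O(Q^2K^{-10})$, by Cauchy's inequality and \eqref{RS}. The completed sum is at most
\[
\sum_{c>K^{10}}\ \sum_{d\le2Q/c}\ \sum_{b\,(d)}|A_1(gb/d)A_2(g'b/d)|\ll\cL^CK^2\sum_{c>K^{10}}\frac{Q^2}{c^2}\ll\cL^CQ^2K^{-8}.
\]

\emph{The terms with $c\le K^{10}$.} Put $x=gn-g'n'\ne0$. Detect $(d,r)=1$ by a M\"obius sum over $r_1\mid r$, and pass to the complementary modulus $\ell=r_1|x|/d$. With $W_1(y)=|y|W(|y|)$, the sum over $d\equiv0\ (r_1)$ becomes
\[
\frac Qc\sum_{\substack{\ell\ll L_0\\ r_1\mid\ell}}\frac1\ell\sum_{b\,(\ell)}e\Big(\frac{bx}\ell\Big)W_1\Big(\frac{L_0x}{\ell Y}\Big),\qquad L_0=\frac{cr_1Y}Q.
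\]
This vanishes at $x=0$, so the condition $x\ne0$ may be dropped.

Apply Fourier inversion to the smooth function $W_1$. For $\ell\asymp R$, the result is dominated by averages of
\[
\big|A_1\big(g(b/\ell+\beta)\big)A_2\big(g'(b/\ell+\beta)\big)\big|\quad\text{over}\quad|\beta|\le\frac{2^iL_0}{RY},
\]
taken with weights $O(2^{-10i})$ for $i\ge0$. By Lemma \ref{lem:add} with $T\asymp2^iL_0/R$, this range contributes
\[
\ll\frac Q{cR}\cdot K^2R^2\cdot\frac{L_0}R\,\cL^C=K^2r_1Y\cL^C.
\]
Summing over $R$, $r_1$ and $c$ gives $O(\cL^CK^{16}Y)=O(\cL^CQ^2K^{-12})$. Since $\cL^C\le K$ for large $Q$, the proof is complete.
\end{proof}

\section{The diagonal: Euler products in the random model}\label{sec:diag}

Put $L_p(\tau)=\sum_{i\ge0}\lambda(p^i)X(p)^i(p^i)^{-1/2-\mathrm i\tau}$. Let $P_k(\tau)$ be the product of these factors over $y_k<p\le y_{k-1}$, and let $P_0(\tau)$ be the product over $p\le z$. In this section $x_k$ and $M$ denote their values at shift $0$.

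Each $|L_p|$ is bounded above and below, and $\E L_p=1$, $\E|L_p-1|^2=\sigma_p$. Hence $\E|L_p|^4=1+O(\sigma_p)$. By \eqref{mertens}, $\E|P_k|^4\ll1$ for $k\ge1$, and $\E|P_0|^4\ll J^C$.

\subsection{The primes $p\le z$}

\begin{lem}\label{lem:small}
We have $\E|M|^2\ll J^C$ and $\E|P_0(\tau)M|^2\ll(1+|\tau|\log z)^C$.
\end{lem}

\begin{proof}
The numbers $\mu_\Pi(p^l)p^{-l/2}$ are the Fourier coefficients of $1/L_p$. They are $O(\sqrt{\sigma_p})$ for $l\ge1$ and vanish for $l>4$. This gives the first bound.

Put $M_1=P_0(0)^{-1}-M$, which is supported on $n>z^J$. Rankin's trick gives
\[
\E|M_1|^4\le e^{-4J}\sum_{p\mid n\Rightarrow p\le z}\frac{(|\mu_\Pi|*|\mu_\Pi|)(n)^2}{n^{1-2/\log z}}\ll e^{-4J}J^C.
\]
So $\E|P_0(\tau)M_1|^2\ll1$ by Cauchy's inequality. The quotient $L_p(\tau)/L_p(0)$ has mean $1$, and therefore
\[
\E\Big|\frac{L_p(\tau)}{L_p(0)}\Big|^2=1+O\Big(\sum_{l\ge1}\frac{|\lambda(p^l)|^2}{p^l}\min(1,|\tau|\log p^l)\Big).
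\]
By \eqref{RS} and \eqref{H}, these error terms sum over $p\le z$ to $O(\log(2+|\tau|\log z))$.
\end{proof}

\subsection{The primes $p>z$}

For $m/2<k\le J_1$ put
\[
\rho=\rho_k(\tau)=\sum_{y_k<p\le y_{k-1}}\frac{|\lambda(p)|^2\cos(\tau\log p)}p,\qquad\eta_k=\sum_{y_k<p\le y_{k-1}}\Big(\sigma_p-\frac{|\lambda(p)|^2}p\Big).
\]
Let $\epsilon_0=z^{-1/20}$, so that $\epsilon_0\le e^{-J^{99}}$. We have $\sum_k\eta_k\ll1$ by \eqref{H}. The choice of $y_k$ gives
\begin{equation}\label{rho}
1-\rho_k(\tau)\ll\min\big(1,(\tau\cL e^{-k})^2\big)+z^{-2/17}.
\end{equation}

\begin{lem}\label{lem:gauss}
For complex $a$ with $|a|\le J^{20}$,
\begin{align*}
\E\,e^{ax_k}&=\exp\big(a^2/4+O(\epsilon_0)\big),\\
\E\,|P_k(\tau)|^2e^{ax_k}&=\exp\big(1+\eta_k+a\rho+a^2/4+O(\epsilon_0)\big),\\
\E\,P_k(\tau)e^{-ix_k^*(\tau)}e^{ax_k}&=\exp\big(1/4+a\rho/2+a^2/4+O(\epsilon_0)\big).
\end{align*}
These formulae remain true if the primes dividing some $q\le2Q$ are deleted from any of the sums or products.
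\end{lem}

\begin{proof}
Each expectation factors over the primes. Put $\xi=\lambda(p)X(p)/\sqrt p$ and $\xi_\tau=\xi p^{-i\tau}$, so that $\xi\ll z^{-1/17}$. We have $L_p(\tau)=1+\xi_\tau+R_p$, where $R_p$ is orthogonal to $1$, $\xi$ and $\bar\xi$. Expand the exponentials to second order. Up to $O(J^{80}\sigma_pz^{-1/17})$, the logarithms of the three local factors are
\[
\frac{a^2|\xi|^2}4,\qquad\sigma_p+a|\xi|^2\cos(\tau\log p)+\frac{a^2|\xi|^2}4,\qquad\frac12\E(\re\xi_\tau+a\re\xi)^2.
\]
In the last expression we used $\E\xi_\tau^2=0$. Now sum over $p$. Deleting $O(\cL)$ primes changes the sums by $O(\cL J^{40}z^{-2/17})$.
\end{proof}

\subsection{Polynomial majorants}

Let $d_k=k^{30}$ and $r_k(x)=(k^{10}x)^{2d_k}/(2d_k)!$. Write $\psi_{k,u}(x)=\psi(k^{10}(x-u))$. Let $T_{k,u}$ and $E_k$ be the Taylor polynomials at $0$, of degree $2d_k-1$, of $\psi_{k,u}(x)$ and $e^{-ix}$. On the real line each differs from its function by at most $r_k$. The polynomial $G_{k,u}=T_{k,u}+3e^kr_k$ therefore satisfies
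\begin{equation}\label{major}
\max(\psi_{k,u},|T_{k,u}|)\le G_{k,u}\le\psi_{k,u}+4e^kr_k,\qquad|\psi_{k,u}-T_{k,u}|\le e^{-k}G_{k,u}.
\end{equation}
Since $r_k(x)\le2k^{-2d_k}\cosh(k^{11}x)$, Lemma \ref{lem:gauss} gives
\begin{equation}\label{rsmall}
\E\,r_k(x_k)^4=\E\,r_k(x_k^*(\tau))^4\le e^{-k^{30}}.
\end{equation}

\begin{lem}\label{lem:cell}
For $m/2<k\le J_1$ and $|u|\le k$,
\begin{align}
\E\,G_{k,u}(x_k)&=\fp_k(u)\big(1+O(k^{-2})\big),\label{c0}\\
\E\,|P_k(\tau)|^2G_{k,u}(x_k)&=e^{2u}\fp_k(u)\exp\big(\eta_k+O(k^{-2}+k|1-\rho|)\big),\label{c2}\\
\E\,P_k(\tau)E_k(x_k^*(\tau))T_{k,u}(x_k)&=e^u\fp_k(u)\exp\big(O(k^{-2}+k|1-\rho|)\big),\label{c1}\\
\E\,P_k(\tau)E_k(x_k^*(\tau))&=e^{1/4}\big(1+O(k^{-2})\big).\label{cgain}
\end{align}
Primes may be deleted as in Lemma \ref{lem:gauss}.
\end{lem}

\begin{proof}
By H\"older's inequality and \eqref{rsmall}, replacing the polynomials by $\psi_{k,u}$ and $e^{-ix}$ costs $O(e^{-k^{29}})$. Let $\mathfrak g(x)=\pi^{-1/2}e^{-x^2}$. By Fourier inversion and Lemma \ref{lem:gauss}, the first three expectations are then, up to $O(\epsilon_0)$, the integrals of $\psi_{k,u}$ against
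\[
\mathfrak g(x),\qquad e^{1+\eta_k}\mathfrak g(x-\rho),\qquad e^{1/4}\mathfrak g(x-\rho/2).
\]
On $|x-u|\le k^{-3}$ each density is constant up to a factor $1+O(k^{-2})$. The rest of the line contributes $O(e^{-k^3})$. The main terms exceed $e^{-2k^2}$, so all these errors are acceptable. Finally,
\[
e\,\mathfrak g(u-\rho)=\mathfrak g(u)e^{2u+O(k|1-\rho|)},\qquad e^{1/4}\mathfrak g(u-\rho/2)=\mathfrak g(u)e^{u+O(k|1-\rho|)}.
\]
Formula \eqref{cgain} is the case $a=0$ of Lemma \ref{lem:gauss}.
\end{proof}

\section{Mean values along a path: proof of Theorem \ref{thm:path}}\label{sec:path}

Put $G_\bu=\prod_{k>j}G_{k,u_k}(x_k(t))$, so that $G_\bu\ge\Psi_\bu$. We prove \eqref{mv0} and \eqref{mv2} with $G_\bu$ in place of $\Psi_\bu$. The quantities $\fp(\bu)$, $e^{S(\bu)}\fp(\bu)$ and $e^{2S(\bu)}\fp(\bu)$ all exceed $e^{-J^4}$, so errors $O_w(e^{-J^5})$ may be ignored.

Each $G_{k,u}$ is non-negative on $\mathbb R$, and so equals $|H_{k,u}|^2$ there for a complex polynomial $H_{k,u}$ of degree $d_k$. The polynomials $G_{k,u},H_{k,u},T_{k,u},E_k,r_k$ are bounded on $[-1,1]$, so their coefficients are $e^{O(d_k)}$. Take boundedly many of them for each $k>j$, evaluate them at $x_k$ or $x_k^*$, and multiply the results together and by $M$. The product has size at most
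\begin{equation}\label{size}
\exp\Big(C\sum_{k>j}d_k\log y_{k-1}+CJ\log z\Big)\le\exp\big(Cj^{30}e^{-j}\cL\big).
\end{equation}
For $j\ge m$ this is at most $e^{D_j/30}$, and for $j\ge m/2$ it is at most $Q^{1/100}$. Thus \eqref{mv0} follows from \eqref{orth} and \eqref{c0}.

\subsection{The upper bound \eqref{mv2}}

Apply Theorem \ref{thm:sieve} with $K=e^{D_j/30}$ and $F=M\prod_{k>j}H_{k,u_k}(x_k)$. Since $D_j\gg J^{140}$, its error term is negligible. It remains to bound $\E\,G_\bu|MB(h)|^2$, with the primes dividing $q$ deleted from the $x_k$.

Condition on the $X(p)$ with $p\le y_j$; these determine $G_\bu$ and $M$. Put $\mathcal P=P_0\prod_{k>j}P_k$. By orthogonality, the conditional mean of $|B(h)|^2$ is
\[
\sum_{n\ y_j\text{-rough}}\frac{|\lambda(n)|^2}n\Big|U\Big(\frac{\log(Q^2/n)}{D_j}\Big)\Big|^2,\qquad U(x)=\int\widehat v(\tau)\,\mathcal P\Big(h+\frac\tau{D_j}\Big)e^{i\tau x}d\tau.
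\]
By Lemma \ref{lem:rough}, the terms for which the argument of $U$ lies in a given unit interval have total weight $O(D_j/\log y_j)=O(j^{40})$. Sobolev's inequality and Plancherel's theorem bound the sum by a constant times
\begin{equation}\label{planch}
j^{40}\int\big(|U|^2+|U'|^2\big)\,dx\ll j^{40}\int(1+\tau^2)|\widehat v(\tau)|^2\Big|\mathcal P\Big(h+\frac\tau{D_j}\Big)\Big|^2d\tau.
\end{equation}

Put $\tau'=h+\tau/D_j$. Since $D_j\le D_m$, we have $|\tau'|\cL e^{-k}\le(3+|\tau|)j^{-40}e^{j-k}$. By \eqref{rho}, the sum $\sum_{k>j}k|1-\rho_k(\tau')|$ is $O(1)$ for $|\tau|\le j^{30}$. For larger $|\tau|$ it is $\ll(j+\log|\tau|)\log|\tau|\ll|\tau|^{1/10}$. Independence, Lemma \ref{lem:small} and \eqref{c2} now give
\[
\E\,G_\bu|M\mathcal P(\tau')|^2\ll e^{2S(\bu)}\fp(\bu)\exp\big(C|\tau|^{1/10}\big).
\]
Since $\widehat v(\tau)\ll e^{-\sqrt{|\tau|}}$, inserting this in \eqref{planch} proves \eqref{mv2}.

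We record one consequence. The profiles $v_l(x)=\omega(x-l)-\omega(x-l-1)$, for $l\ge0$, split $B^\sharp$ into $O(\cL/D_m)=O(e^mm^{-40})$ window sums of scale $m$. Hence, for an $m$-path $\bu$,
\begin{equation}\label{sharpL2}
\bE\big[G_\bu|M(t)Z^\sharp(t+h)|^2\big]\ll\|w\|\,e^{2m}e^{2S(\bu)}\fp(\bu).
\end{equation}

\subsection{The lower bound \eqref{mv1}}

We test $Z^\sharp$ against a unimodular factor that removes the phase of the Euler product. Put
\[
\Theta=\prod_{k>m/2}e^{-ix_k^*(t+h)},\qquad\widetilde\Theta=\prod_{k>m/2}E_k(x_k^*(t+h)),\qquad T_\bu=\prod_{k>m}T_{k,u_k}(x_k(t)).
\]
With $\theta$ and $Z^\sharp$ evaluated at $t+h$, the left side of \eqref{mv1} is at least $\re\bE[e^{-i\theta}Z^\sharp M\Theta\Psi_\bu]$.

By \eqref{major},
\[
|\Theta\Psi_\bu-\widetilde\Theta T_\bu|\le(e^{-m}+R)G_\bu,\qquad R=\prod_{k>m/2}\big(1+r_k(x_k^*(t+h))\big)-1.
\]
We have $R^2\le(1+R)^2-1$. Evaluate the two resulting products by \eqref{orth}, \eqref{rsmall} and \eqref{c0}. This gives
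\[
\bE[R^2G_\bu]\ll\|w\|\,\fp(\bu)\sum_{k>m/2}e^{-k^{28}}\ll\|w\|e^{-2m}\fp(\bu).
\]
By Cauchy's inequality and \eqref{sharpL2}, we may therefore replace $\Theta\Psi_\bu$ by $\widetilde\Theta T_\bu$ at a cost $O(\|w\|e^{S(\bu)}\fp(\bu))$.

The polynomial $F=M\widetilde\Theta T_\bu$ has size at most $Q^{1/100}$ by \eqref{size}. We also have
\[
e^{-i\theta}Z^\sharp=B^\sharp+\mathfrak X(\tfrac12+it+ih)\overline{B^\sharp}.
\]

In the contribution of the second term, every factor extends holomorphically in $t$, and $w$ decays rapidly on horizontal lines. Move the integral to $\im t=-1/20$. No pole is crossed, because $1/20<1/2-\vartheta$. On the new line $\mathfrak X\ll Q^{-1/5}$ and $F\ll Q^{1/50}$. The continuation of $\overline{B^\sharp}$ has mean square $O(Q^{1/5})$ over $\chi$, by the large sieve. So this term contributes $O_w(Q^{-1/20})$.

In the first term, the $t$-integral annihilates all $n>Q^{1/50}$, because $\widehat w$ has compact support. On the remaining $n$ the weight in $B^\sharp$ equals $1$, and \eqref{orth} applies. For each $q$, the expectation factors as
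\[
\E^{(q)}[P_0(h)M]\prod_{m/2<k\le m}\E^{(q)}[P_k(h)E_k]\prod_{k>m}\E^{(q)}[P_k(h)E_kT_{k,u_k}].
\]
The first factor is $1$, since $P_0(h)M$ is a power series in the $X(p)$ with constant term $1$. For $k>m$ we have $k|1-\rho_k(h)|\ll k^{-2}$ by \eqref{rho}. So \eqref{c1} and \eqref{cgain} show that the product is
\[
e^{m/8}e^{S(\bu)}\fp(\bu)\big(1+O(1/m)\big).
\]
For large $m$ this dominates the earlier errors, and \eqref{mv1} follows. \qed

\section{Sign changes: proof of Corollaries \ref{cor:main} and \ref{cor:deriv}}\label{sec:zeros}

It suffices to count over $Q\le q\le2Q$. Let $\mathcal I'$ be the middle third of $\mathcal I$, with centre $t_0$. Take
\[
w(t)=\varepsilon^{-1}\psi((t-t_0)/\varepsilon),\qquad 0<\varepsilon\le1.
\]
Theorem \ref{thm:path} applies to $w$ and to $(1+t^2)w$. Both have norm $\asymp1$, uniformly in $\varepsilon$. We shall choose $m$ first, then $\varepsilon$, and then let $Q\to\infty$.

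By \eqref{AFE},
\begin{equation}\label{decomp}
Z=Z^\sharp+Z^\flat,\qquad Z^\flat=\sum_{m<j\le J_1}2\re(e^{i\theta}B_j)+Z_\infty,
\end{equation}
where $B_j$ is the window sum of scale $j$ with profile $\omega(x)-\omega(xD_j/D_{j-1})$.

Put $\delta=1/D_m$. Fix a smooth $\kappa\ge0$ of integral $1$ supported on $[-1,1]$, and let $\kappa_\delta(h)=\delta^{-1}\kappa(h/\delta)$. Define
\[
I(t)=\int|Z^\sharp(t+h)|\kappa_\delta(h)\,dh,\qquad I_0(t)=\int Z^\sharp(t+h)\kappa_\delta(h)\,dh.
\]

\subsection{Paths above a barrier}

Let $(b_j)_{m\le j\le J_1}$ be given, with $b_m=0$. Let $\mathcal U$ be the set of $m$-paths such that $u_{m+1}+\dots+u_j\ge b_j$ for all $j$. Let $\mathfrak P_j$ be the sum of $\fp(\bu')$ over the $j$-paths $\bu'$ that are tails of members of $\mathcal U$. For $a\in\{0,1,2\}$ put
\[
\Phi_a=\sum_{\bu\in\mathcal U}e^{-aS(\bu)}\Psi_\bu.
\]
Since $\psi$ is a partition of unity,
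\[
\Phi_0\le1,\qquad\Phi_1^2\le\Phi_0\Phi_2,\qquad\Phi_1\le e^{-b_j}\sum_{\bu'}e^{-S(\bu')}\Psi_{\bu'}.
\]
The last inequality discards the primes that are too large to be used as twists at scale $j$.

Apply Cauchy's inequality for each $\bu'$, followed by \eqref{mv0} and \eqref{mv2}. For any window sum $B$ of scale $j$ and $|h|\le3\delta$, we obtain
\begin{equation}\label{L1}
\bE\big[(1+t^2)\Phi_1|M(t)B(t+h)|\big]\ll j^{20}e^{-b_j}\mathfrak P_j.
\end{equation}
Lemmas \ref{lem:deep} and \ref{lem:small}, with the large sieve for $M$, give
\begin{equation}\label{L1deep}
\bE\big[\Phi_1|M(t)|\big(|Z_\infty(t+h)|+|Z_\infty'(t+h)|\big)\big]\ll_we^{-b_{J_1}}J^C.
\end{equation}

\begin{lem}\label{lem:signed}
For $|h_0|\le2\delta$ we have $\bE[\Phi_1|M(t)I_0(t+h_0)|]\ll m^{20}\mathfrak P_m$.
\end{lem}

\begin{proof}
Split $B^\sharp$ by the profiles $v_l$. In each term integrate by parts twice in $h$, integrating $(Q^2/n)^{ih}$ and differentiating $e^{i\theta}Q^{-2ih}\kappa_\delta(h)$. By \eqref{theta}, the second derivative of the latter is $O((1+t^2)D_m^3)$. The profile becomes $D_m^{-2}x^{-2}v_l(x)$, and $(l+1)^2x^{-2}v_l(x)$ is admissible. Now use \eqref{L1} and sum over $l$.
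\end{proof}

\begin{lem}\label{lem:detect}
For each large even $m$, let $\mathcal A$ be a set of pairs $(\chi,t)$, and let $\mathcal R\ge0$ be a function with $I\le\mathcal R$ outside $\mathcal A$. Suppose that
\begin{equation}\label{hyp}
\bE[\Phi_1|M|\mathcal R]\ll m^{23}\mathfrak P_m
\end{equation}
for $Q$ large in terms of $m$ and $\varepsilon$, with a constant independent of both. Then, for some fixed $m$,
\[
\sum_{\substack{Q\le q\le2Q\\ (q,\fq)=1}}\ \sumstar_{\chi\,(q)}\operatorname{meas}\{t\in\mathcal I':(\chi,t)\in\mathcal A\}\gg Q^2\mathfrak P_m.
\]
\end{lem}

\begin{proof}
By \eqref{mv1}, $\bE[\Phi_1|M|I]\gg e^{m/8}\mathfrak P_m$. Fix $m$ so large that this is at least twice the bound in \eqref{hyp}. Then $\bE[\mathbf 1_{\mathcal A}\Phi_1|M|I]\gg\mathfrak P_m$.

By \eqref{sharpL2}, $\bE[\Phi_2|M|^2I^2]\ll e^{2m}\mathfrak P_m$. Cauchy's inequality therefore yields
\[
\bE[\mathbf 1_{\mathcal A}\Phi_0]\gg e^{-2m}\mathfrak P_m.
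\]
By \eqref{mv0}, the range $t\notin\mathcal I'$ contributes $O(\mathfrak P_m\int_{\mathbb R\setminus\mathcal I'}w)$ to the left side. For small fixed $\varepsilon$ this is less than half of the lower bound. Since $\Phi_0\le1$ and $w$ is bounded, the lemma follows.
\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}

Take $b_j=(j-m)^{1/4}$. We claim that
\begin{equation}\label{Pj}
\mathfrak P_m\gg J^{-1/2},\qquad\mathfrak P_j\ll j^3J^{-1/2}.
\end{equation}
Let $\mathcal N_k$ be independent centred Gaussians of variance $1/2$, and round each $\mathcal N_k$ up to $k^{-10}\mathbb Z$. The rounded sequence equals a given path $\bu$ with probability $\asymp\fp(\bu)$.

Every partial sum of a tail counted by $\mathfrak P_j$ is at least $-j^2$, and rounding changes partial sums by less than $1$. The second claim thus follows from \eqref{ballot} when $j\le J/2$. It is trivial otherwise.

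For the first claim, \eqref{ballot} shows that the Gaussian walk respects the barrier with probability $\gg J^{-1/2}$. We must exclude the event that $|\mathcal N_k|>k-1$ for some $k$. For $k\le J/2$, condition on the steps up to $k$ and apply the upper bound in \eqref{ballot} to the later steps. The excluded probability is then $O(e^{-k}J^{-1/2})$. For $k>J/2$ it is $O(e^{-k})$. The total is $O(e^{-m}J^{-1/2})$, which proves \eqref{Pj}.

Let $\mathcal A$ be the set of $(\chi,t)$ for which $Z$ changes sign on $[t-\delta,t+\delta]$. Outside $\mathcal A$ the $\kappa_\delta$-averages of $Z$ and $|Z|$ have the same modulus, so
\[
I(t)\le\mathcal R:=|I_0(t)|+2\int|Z^\flat(t+h)|\kappa_\delta(h)\,dh.
\]
By \eqref{decomp}, \eqref{L1}, \eqref{L1deep}, \eqref{Pj} and Lemma \ref{lem:signed},
\[
\bE[\Phi_1|M|\mathcal R]\ll\Big(m^{20}+\sum_{j>m}j^{23}e^{-(j-m)^{1/4}}+o(1)\Big)\mathfrak P_m\ll m^{23}\mathfrak P_m.
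\]
Lemma \ref{lem:detect} gives total measure $\gg Q^2J^{-1/2}$. Each zero of odd order accounts for measure at most $2\delta\ll1/\log Q$. This proves the corollary. \qed

\subsection{Proof of Corollary \ref{cor:deriv}}

Take $b_j=-(j-m)/2$. A centred Gaussian walk stays above this line forever with positive probability. So $\mathfrak P_m\gg1$ and $\mathfrak P_j\ll1$.

Up to a constant factor, $\Lambda(1/2+it,\Pi\times\chi)$ is the real function $f(t)=|\gamma(1/2+it)|Z(t)$. Let $\mathcal A$ be the set of $(\chi,t)$ for which $f'$ vanishes somewhere on $[t-3\delta,t+3\delta]$.

Outside $\mathcal A$, the function $f$ is monotone on that interval. Hence, for $|h|\le\delta$, the value $f(t+h)$ lies between the $\kappa_\delta$-averages of $f$ about $t-2\delta$ and $t+2\delta$. Divide by $|\gamma(1/2+it)|$, use \eqref{theta}, and subtract the constant $Z^\flat(t)$. After averaging over $h$, we find that
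\[
I(t)\ll|I_0(t-2\delta)|+|I_0(t+2\delta)|+\int_{-3\delta}^{3\delta}\big(|(Z^\flat)'(t+h)|+|Z(t+h)|\big)\,dh.
\]
Let $\mathcal R$ be a suitable constant multiple of the right side.

We have
\[
(e^{i\theta}B_j)'=ie^{i\theta}\big((\theta'-2\cL)B_j+D_j\widetilde B_j\big),
\]
where the profile of $\widetilde B_j$ is $x$ times that of $B_j$. By \eqref{L1}, \eqref{L1deep} and Lemma \ref{lem:signed},
\[
\bE[\Phi_1|M|\mathcal R]\ll m^{20}+\sum_{j>m}\frac{D_j}{D_m}\,j^{20}e^{(j-m)/2}+O_{m,w}\big(\delta\,e^{J/2}J^C\big).
\]
Here $D_j/D_m=(j/m)^{40}e^{m-j}$ and $\delta\ll_me^{-J}$, so the right side is $O(m^{20})$.

Lemma \ref{lem:detect} gives total measure $\gg Q^2$. Each zero of $f'$ accounts for measure at most $6\delta\ll1/\log Q$. This proves the corollary. \qed

\begin{thebibliography}{CLMR23}

\bibitem[AF26]{AF26} L. Alp\"oge and R. Furman, More than two thirds of the zeta zeros are simple and on the critical line, arXiv:2608.13637.

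\bibitem[ABR20]{ABR20} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture. I, arXiv:2007.00988.

\bibitem[BH97]{BH97} C. J. Bushnell and G. Henniart, An upper bound on conductors for pairs, \emph{J. Number Theory} 65 (1997).

\bibitem[CL14]{CL14} V. Chandee and X. Li, The eighth moment of Dirichlet $L$-functions, \emph{Adv. Math.} 259 (2014).

\bibitem[CLMR23]{CLMR23} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, The eighth moment of Dirichlet $L$-functions II, arXiv:2307.13194.

\bibitem[Con83]{Con83} J. B. Conrey, Zeros of derivatives of Riemann's $\xi$-function on the critical line, \emph{J. Number Theory} 16 (1983).

\bibitem[CIS11]{CIS11} J. B. Conrey, H. Iwaniec and K. Soundararajan, Asymptotic large sieve, arXiv:1105.1176.

\bibitem[CIS13]{CIS13} J. B. Conrey, H. Iwaniec and K. Soundararajan, Critical zeros of Dirichlet $L$-functions, \emph{J. reine angew. Math.} 681 (2013).

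\bibitem[CKLT26]{CKLT26} J. B. Conrey, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, Critical zeros and unconditional mean value theorems for twisted $\mathrm{PGL}(2)$ and $\mathrm{PGL}(3)$ $L$-functions, arXiv:2607.00282.

\bibitem[Gal70]{Gal70} P. X. Gallagher, A large sieve density estimate near $\sigma=1$, \emph{Invent. Math.} 11 (1970).

\bibitem[Haf83]{Haf83} J. L. Hafner, Zeros on the critical line for Dirichlet series attached to certain cusp forms, \emph{Math. Ann.} 264 (1983).

\bibitem[HL21]{HL21} G. H. Hardy and J. E. Littlewood, The zeros of Riemann's zeta-function on the critical line, \emph{Math. Z.} 10 (1921).

\bibitem[Har20]{Har20} A. J. Harper, Moments of random multiplicative functions, I, \emph{Forum Math. Pi} 8 (2020).

\bibitem[Har23]{Har23} A. J. Harper, The typical size of character and zeta sums is $o(\sqrt x)$, arXiv:2301.04390.

\bibitem[HS22]{HS22} W. Heap and K. Soundararajan, Lower bounds for moments of zeta and $L$-functions revisited, \emph{Mathematika} 68 (2022).

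\bibitem[Hoo75]{Hoo75} C. Hooley, On the Barban--Davenport--Halberstam theorem. I, \emph{J. reine angew. Math.} 274/275 (1975).

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem[Kim06]{Kim06} H. H. Kim, A note on Fourier coefficients of cusp forms on $\mathrm{GL}_n$, \emph{Forum Math.} 18 (2006).

\bibitem[Lam26]{Lam26} Y. Lamzouri, A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line, arXiv:2609.02882.

\bibitem[Lev74]{Lev74} N. Levinson, More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$, \emph{Adv. Math.} 13 (1974).

\bibitem[LWY05]{LWY05} J. Liu, Y. Wang and Y. Ye, A proof of Selberg's orthogonality for automorphic $L$-functions, \emph{Manuscripta Math.} 118 (2005).

\bibitem[LRS99]{LRS99} W. Luo, Z. Rudnick and P. Sarnak, On the generalized Ramanujan conjecture for $\mathrm{GL}(n)$, \emph{Proc. Sympos. Pure Math.} 66, Part 2 (1999).

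\bibitem[MS04]{MS04} W. M\"uller and B. Speh, Absolute convergence of the spectral side of the Arthur trace formula for $\mathrm{GL}_n$, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem[PP95]{PP95} R. Pemantle and Y. Peres, Critical random walk in random environment on trees, \emph{Ann. Probab.} 23 (1995).

\bibitem[RY23]{RY23} M. Radziwi\l\l\ and L. Yang, Non-vanishing of twists of $\mathrm{GL}_4(\mathbb A_{\mathbb Q})$ $L$-functions, arXiv:2304.09171.

\bibitem[Sel42]{Sel42} A. Selberg, On the zeros of Riemann's zeta-function, \emph{Skr. Norske Vid.-Akad. Oslo I} (1942), no. 10.

\end{thebibliography}

\end{document}
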